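\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fr}{\mathfrak{r}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The Weyl bound for almost all self-dual forms]{The Weyl bound for almost all self-dual $\mathrm{GL}(3)$ $L$-functions in a small family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the first moment of $\GL(3)\times\GL(2)$ central values in a short spectral interval around $T$, simultaneously for many self-dual $\GL(3)$ forms. For every large $T$, the Lindel\"of-on-average bound holds down to intervals of length one for all but $O(T^{9/32})$ of the $\asymp T^{3/10}$ forms with spectral parameter at most $T^{3/20}$. This gives the Weyl bound for these forms. For a single form, the same theorem lowers the $t$-aspect exponent $4/7$ of Dasgupta, Leung and Young to $41/73$, uniformly in the spectral parameter up to $T^{1/8}$.
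\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a self-dual Hecke--Maass cusp form for $\SL(3,\Zz)$, with Langlands parameter $(i\nu_\phi,0,-i\nu_\phi)$, $\nu_\phi>0$. Let $f_j$ run over the Hecke--Maass cusp forms for $\SL(2,\Zz)$, with spectral parameters $t_j>0$. The bounds
\[
|L(1/2+it,\phi)|^2\ll(|t|+1)^{\theta+\epsilon},\qquad L(1/2,\phi\times f_j)\ll t_j^{\theta+\epsilon}
\]
hold with $\theta=3/2$ by convexity, and the case $\theta=1$ is the \emph{Weyl bound}. Lapid \cite{Lap} showed that $L(1/2,\phi\times f_j)\ge0$, so such bounds follow from estimates for
\[
\cM_\phi(T,M)=\sum_{|t_j-T|\le M}L(1/2,\phi\times f_j)+\int_{T-M}^{T+M}|L(1/2+it,\phi)|^2\,dt .
\]
In this way Xiaoqing Li \cite{Li} obtained $\theta=11/8$, McKee, Sun and Ye \cite{MSY} obtained $4/3$, and Nunes \cite{Nun} obtained $5/4$. Lin, Nunes and Qi \cite{LNQ} reached $\theta=6/5$ by proving
\begin{equation}\label{LNQ}
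\cM_\phi(T,M)\ll_{\phi,\epsilon}MT^{1+\epsilon}+T^{5/4+\epsilon}M^{-1/4}.
\end{equation}
After work of Pal \cite{Pal}, Dasgupta, Leung and Young \cite{DLY} replaced the last term by $T^{7/6+\epsilon}M^{-1/6}$. This gives the Lindel\"of-on-average bound $MT^{1+\epsilon}$ for $M\ge T^{1/7}$, and $\theta=8/7$. One expects the bound $MT^{1+\epsilon}$ for all $M\ge1$, which would give $\theta=1$.

\subsection{Statement of results}
We reduce the second term in \eqref{LNQ}, make it uniform in $\phi$, and show that it cannot be large for many $\phi$ at once.

\begin{thm}\label{main}
Let $1\le M\le T/2$ and $T/M\le V\le T$. For any set $\cG$ of self-dual Hecke--Maass cusp forms for $\SL(3,\Zz)$ with $\nu_\phi\le V^{3/20}$, we have
\begin{equation}\label{mainbound}
\sum_{\phi\in\cG}\cM_\phi(T,M)\ll_\epsilon T^\epsilon\Big(|\cG|MT+(|\cG|MT)^{1/2}V^{41/64}\Big).
\end{equation}
\end{thm}

There are $\asymp T^{3/10}$ self-dual forms with $\nu_\phi\le T^{3/20}$. For almost all of them we obtain the expected bound in the whole range of $M$. No average over $T$ is taken.

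\begin{cor}\label{almostall}
Let $\epsilon>0$ and $T\ge2$. All but $O_\epsilon(T^{9/32})$ of the self-dual forms with $\nu_\phi\le T^{3/20}$ satisfy
\[
\cM_\phi(T,M)\ll_\epsilon MT^{1+\epsilon}\qquad\text{for all }1\le M\le T/2,
\]
and hence $L(1/2+iT,\phi)\ll_\epsilon T^{1/2+\epsilon}$ and $L(1/2,\phi\times f_j)\ll_\epsilon T^{1+\epsilon}$ for every $f_j$ with $|t_j-T|\le1$.
\end{cor}

Indeed, for each dyadic $M$ let $\cG$ be the set of forms with $\cM_\phi(T,M)>MT^{1+\epsilon}$. Then \eqref{mainbound}, with $V=T$ and $\epsilon/2$ in place of $\epsilon$, gives $|\cG|\ll T^{9/32-\epsilon}$. For the $t$-aspect, use the standard inequality $|L(1/2+iT,\phi)|^2\ll T^\epsilon(1+\cM_\phi(T,\log^2T))$.

For a single form we take $V=T/M$, and then $M=T^{9/73}$.

\begin{cor}\label{single}
If $1\le M\le T/2$ and $\nu_\phi\le(T/M)^{3/20}$, then
\[
\cM_\phi(T,M)\ll_\epsilon MT^{1+\epsilon}+T^{73/64+\epsilon}M^{-9/64}.
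\]
In particular, uniformly for $\nu_\phi\le T^{1/8}$ and $|t_j-T|\le 1$,
\[
L(1/2+iT,\phi)\ll_\epsilon T^{41/73+\epsilon},\qquad L(1/2,\phi\times f_j)\ll_\epsilon T^{82/73+\epsilon}.
\]
\end{cor}

\subsection{Remarks on earlier work}
The closest work is \cite{DLY}, which builds on Aggarwal, Leung and Munshi \cite{ALM}. There the second moment of $L(1/2+it,\phi)$ is reduced to a large sieve inequality for $S(\bar k,n;c)n^{iy}$ with $k$ fixed. That inequality is proved by duality, Poisson summation, reciprocity and Weil's bound for twisted Kloosterman sums. Section \ref{secKl} uses the same four steps. The authors of \cite{DLY} also considered letting $k$ vary, and report that this alone gives no gain. Related bilinear forms occur in Young's work \cite{You2} on the $\GL(3)$ spectral large sieve.

The passage from $\cM_\phi$ to a dual moment follows \cite{LNQ}, and through it Conrey--Iwaniec \cite{CI} and Young \cite{You}. We repeat it in order to track the dependence on $\phi$. Exact forms of this reciprocity are in \cite{Kwan,HK,GHLN}, and \cite{HK} gives bounds uniform in $\phi$ for long intervals. Khan and Young \cite{KY} studied $|L(1/2+it,\phi)|^2$ on average over self-dual $\phi$ in the different range $|t|\ll\nu_\phi$.

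\subsection{Method of the paper}
Sections \ref{secInit} and \ref{secHankel} lead to
\[
M\int_{|t|\le U}\beta(t)L(1/2+it,\phi)\,dt,\qquad U\approx T/M,
\]
with the \emph{same} weight $\beta$ for all $\phi$. The critical part of the $L$-function has length $U^{3/2}$. As in Jutila's method \cite{Jut}, we apply a Farey dissection and the Voronoi formula. With fractions $k/c$ of size $c\approx U^{5/8}$, $k\approx U^{1/8}$, this gives sums of $A_\phi(1,n)S(\bar k,n;c)n^{iy}$ with $n\approx U^{9/8}$ and $y\approx U^{1/4}$. A large sieve over $\phi$ then removes the coefficients $A_\phi(1,n)$ of all the forms at the price of one.

The main new input is the large sieve inequality of Proposition \ref{KLS}. We let $k$ vary, use the $y$-integral to cut the $n$-sum into blocks, and lengthen each block by positivity before applying Poisson summation. Lengthening is a familiar device in large sieve problems (see for instance \cite{HB}). Applied to blocks, it lowers the arithmetic and the archimedean conductor together.

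\subsection{Strength of our results}
We do not prove the Weyl bound for a given $\phi$. The exceptional set in Corollary \ref{almostall} depends on $T$, and we cannot exclude any particular form from it. Its size comes from the exponent $41/32$ in Proposition \ref{dual}. Replacing that exponent by $1$ for a single form amounts to the Lindel\"of-on-average bound for the second moment of $L(1/2+it,\phi)$, which is open.

\section{Preliminaries}

The value of $\epsilon$ may change from line to line, and $x\sim X$ means $X<x\le2X$. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for all $A$. A smooth function is \emph{inert} if it is supported in a fixed compact subset of $(0,\infty)^d$ and its derivatives of order $j$ are $O_j(T^{j\epsilon})$. The variables of an inert function can be separated by Mellin inversion. Implied constants never depend on $\phi$.

We say that a quantity \emph{reduces to} expressions of a given shape if, up to a negligible error, it is a sum or integral of such expressions whose coefficients have a majorant independent of $\phi$ and of total mass $O(T^\epsilon)$. To bound its $\ell^1$ or $\ell^2$ norm over $\phi$, it is then enough to treat one such expression.

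\subsection{Kuznetsov trace formula}
Let $h$ be even, entire and of rapid decay in horizontal strips, and put $g(v)=\int h(t)t\tanh(\pi t)e^{2itv}dt$. Let $\lambda_j(n)$ be the Hecke eigenvalues of $f_j$ and $\tau_{it}(n)=\sum_{ab=n}(a/b)^{it}$. Then (see \cite[(3.17)]{CI} and \cite[\S7]{You})
\begin{multline}\label{Kuz}
\mathcal K_h(n):=\sum_{f_j\text{ even}}h(t_j)\omega_j\lambda_j(n)+\frac1{4\pi}\int h(t)\omega(t)\tau_{it}(n)\,dt\\
=c_0\,\delta_{n,1}g(0)+\sum_\pm c_\pm\sum_{c\ge1}\frac{S(n,\pm1;c)}{c}H^\pm\Big(\frac{4\pi\sqrt n}{c}\Big),
\end{multline}
where $c_0,c_\pm$ are absolute constants,
\[
H^+(x)=\int g(v)\cos(x\cosh v)\,dv,\qquad H^-(x)=\int g(v)\cos(x\sinh v)\,dv,
\]
and the weights satisfy $\omega_j\gg t_j^{-\epsilon}$, $\omega(t)\ge0$, and $\omega(t)\gg|t|^{-\epsilon}$ for $|t|\ge1$.

\subsection{Self-dual $\GL(3)$ forms}
The forms $\phi$ correspond bijectively to the Hecke--Maass cusp forms for $\SL(2,\Zz)$ under the symmetric square lift \cite{Ram}. By Weyl's law there are $\asymp Z^2$ of them with $\nu_\phi\le Z$ for large $Z$, and $O(Z)$ with $|\nu_\phi-Z|\le1$. Their coefficients $A_\phi(m,n)=A_\phi(n,m)$ are real. The Rankin--Selberg $L$-function
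\[
L(s,\phi\times\phi')=\sum_{l,m,n}A_\phi(m,n)A_{\phi'}(m,n)(l^3m^2n)^{-s}
\]
is entire for $\phi\ne\phi'$ \cite[\S7.4]{Gol}. Xiannan Li \cite{LiXn} proved $L(1+\epsilon,\phi\times\phi)\ll\nu_\phi^\epsilon$, so
\begin{equation}\label{RS}
\sum_{m^2n\le X}A_\phi(m,n)^2\ll X(X\nu_\phi)^\epsilon .
\end{equation}
For $\delta\in\{0,1\}$ put
\[
\gamma_\nu(s)=\pi^{-3s/2}\,\Gamma\Big(\frac{s+i\nu}2\Big)\Gamma\Big(\frac s2\Big)\Gamma\Big(\frac{s-i\nu}2\Big),\qquad G^\delta_\nu(s)=\frac{\gamma_\nu(1+\delta-s)}{\gamma_\nu(\delta+s)} .
\]
Then $L(s,\phi)=G^0_{\nu_\phi}(s)L(1-s,\phi)$. Let $s=\sigma+iy$ with $\sigma\le9/10$ bounded. Stirling's formula gives
\begin{equation}\label{St1}
G^\delta_\nu(s)\ll\mathfrak q_\nu(y)^{1/2-\sigma},\qquad \mathfrak q_\nu(y)=(1+|y|)(1+|y+\nu|)(1+|y-\nu|),
\end{equation}
and, for $|y|\ge2\nu+2$,
\begin{equation}\label{St2}
(G^\delta_\nu/G^\delta_0)(s)\ll1,\qquad (G^\delta_\nu/G^\delta_0)'(s)\ll\nu^2/y^2 .
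\end{equation}

\subsection{Voronoi summation formulae}
Let $w\in C_c^\infty(0,\infty)$ have Mellin transform $\widetilde w$, and let $(k,c)=1$. The formula of Miller and Schmid \cite{MS}, in the form of \cite[\S2.2]{GHLN}, expresses $\sum_nA_\phi(1,n)e(nk/c)w(n/N)$ as a linear combination, with absolute coefficients, of the four sums
\begin{equation}\label{Vor}
c\sum_{m\mid c}\sum_{n\ge1}\frac{A_\phi(m,n)}{mn}S(\pm\bar k,n;c/m)\int_{(\sigma)}\widetilde w(s)G^\delta_{\nu_\phi}(s)\Big(\frac{m^2nN}{c^3}\Big)^s ds,
\end{equation}
where $\sigma<1$. Its reverse \cite[Lemma 2.3]{LNQ}, a case of a formula of Miller and Zhou \cite{MZ}, is
\begin{multline}\label{rev}
\sum_{n_2\mid r}\sum_{n_1\ge1}n_2A_\phi(n_1,n_2)S(n_1,\pm1;r/n_2)w(n_1n_2^2)\\
=\frac1r\sum_{n\ne0}A_\phi(1,|n|)\,e\Big(\pm\frac nr\Big)\int w(x)J_\phi\Big(-\frac{xn}{r^3}\Big)dx .
\end{multline}
By \cite[\S14]{Qi}, for $x^{1/3}\gg_J\nu_\phi^2$ the Bessel kernel satisfies
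\begin{equation}\label{Bessel}
J_\phi(\pm x)=\frac{e(\pm3x^{1/3})}{x^{1/3}}\Big(\sum_{j<J}\frac{B_j^\pm(\nu_\phi)}{x^{j/3}}+O_J\Big(\frac{\nu_\phi^{2J}}{x^{J/3}}\Big)\Big),\qquad B_j^\pm(\nu_\phi)\ll_j\nu_\phi^{2j}.
\end{equation}

\subsection{The large sieve}
For $Y\ge1$, Gallagher's lemma \cite{Gal} states that
\begin{equation}\label{Gal}
\int_{-Y}^Y\Big|\sum_na_nn^{iy}\Big|^2dy\ll Y^2\int_0^\infty\Big|\sum_{x<n\le xe^{1/Y}}a_n\Big|^2\frac{dx}x .
\end{equation}
Together with the additive large sieve it gives, for points $\theta$ that are $\delta$-spaced modulo $1$,
\begin{equation}\label{hybrid}
\int_{-Y}^Y\sum_\theta\Big|\sum_{n\le X}a_ne(n\theta)n^{iy}\Big|^2dy\ll(Y/\delta+X)\sum_n|a_n|^2 .
\end{equation}
For one point and $\delta=1$ this is the mean value theorem.

The next lemma uses the method of Duke and Kowalski \cite{DK}.

\begin{lem}\label{family}
For $X,Z\ge1$ and complex numbers $b(m,n)$,
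\[
\sum_{\nu_\phi\sim Z}\Big|\sum_{m^2n\le X}b(m,n)A_\phi(m,n)\Big|^2\ll(XZ)^\epsilon(X+Z^4X^{1/3})\sum|b(m,n)|^2 .
\]
\end{lem}

\begin{proof}
For $X\le Z^3$, Cauchy--Schwarz and \eqref{RS} give the constant $Z^2X\le Z^4X^{1/3}$. Otherwise, restrict $\nu_\phi$ to an interval of length $D\in[1,Z]$. It contains $O(ZD)$ forms. By duality it suffices to bound the norm of the matrix with entries
\[
\sum_{l,m,n}A_\phi(m,n)A_{\phi'}(m,n)e^{-l^3m^2n/X}=\frac1{2\pi i}\int_{(1+\epsilon)}L(s,\phi\times\phi')\Gamma(s)X^sds .
\]
The diagonal entries are $O((XZ)^\epsilon X)$. The conductor of $\phi\times\phi'$ is $O(Z^6D^2)$, so convexity on $\operatorname{Re}s=\epsilon$ bounds the other entries by $(XZ)^\epsilon Z^3D$. Summing over the intervals gives the constant $(Z/D)(X+Z^4D^2)$. Take $D=1$ if $X\le Z^4$, $D=X^{1/2}Z^{-2}$ if $Z^4<X\le Z^6$, and $D=Z$ if $X>Z^6$.
\end{proof}

We shall remove gamma factors by partial integration and Minkowski's inequality, in the following form. If $|\rho_\phi|+|I||\rho_\phi'|\ll1$ on an interval $I$, then
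\begin{equation}\label{sep}
\sum_\phi\Big|\int_I\rho_\phi(y)F_\phi(y)\,dy\Big|^2\ll\sup_{I'}\sum_\phi\Big|\int_{I'}F_\phi(y)\,dy\Big|^2,
\end{equation}
where $I'$ runs over the subintervals of $I$.

\section{Initial steps}\label{secInit}

By positivity we may assume $M\ge T^\epsilon$. We may also assume $M\le T^{1/2}$: for $M\asymp T^{1/2}$ the proof yields \eqref{mainbound} without its second term, and longer intervals can be subdivided. For odd $f_j$ the root number is $-1$, so $L(1/2,\phi\times f_j)=0$. With $h_0(t)=\sum_\pm e^{-(t\pm T)^2/M^2}$ we therefore have
\[
T^{-\epsilon}\cM_\phi\ll\sum_{f_j\text{ even}}h_0(t_j)\omega_jL(1/2,\phi\times f_j)+\frac1{4\pi}\int h_0(t)\omega(t)|L(1/2+it,\phi)|^2dt .
\]
The approximate functional equation \cite[Theorem 5.3]{IK} reads
\begin{gather*}
L(1/2,\phi\times f_j)=\frac1{\pi i}\int_{(3)}\sum_{n_1,n_2}\frac{A_\phi(n_1,n_2)\lambda_j(n_1)}{(n_1n_2^2)^{1/2+u}}\,\Gamma_\phi(u,t_j)\frac{du}u,\\
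\Gamma_\phi(u,t)=e^{u^2}\prod_\pm\frac{\gamma_{\nu_\phi}(1/2+u\pm it)}{\gamma_{\nu_\phi}(1/2\pm it)},
\end{gather*}
and the same holds for $|L(1/2+it,\phi)|^2$ with $\tau_{it}$ in place of $\lambda_j$.

Split $n_1n_2^2$ smoothly into dyadic ranges of size $N$. Only $N\le T^{3+\epsilon}$ matters. For these, move to $\operatorname{Re}u=\epsilon$ and truncate at $|\operatorname{Im}u|\le\log T$. Since $\nu_\phi\le T^{3/20}$, the function $\Gamma_\phi(u,t)$ is holomorphic in $t^2$ and $O(T^{\epsilon})$ in the disc $|t^2-T^2|\le T^2/2$. As $h_0$ is concentrated on $||t|-T|\le M\log T$, we may replace $\Gamma_\phi$ by a Taylor polynomial in $t^2-T^2$ of bounded degree. Thus the smoothed moment reduces to
\[
N^{-1/2}\sum_{n_1,n_2}A_\phi(n_1,n_2)\,w\Big(\frac{n_1n_2^2}N\Big)\mathcal K_h(n_1),\qquad h(t)=h_0(t)\Big(\frac{t^2-T^2}{MT}\Big)^j,
\]
where $j$ is bounded and $w$ is inert. Neither $h$ nor $w$ depends on $\phi$.

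\subsection{Applying the Kuznetsov formula}
Up to a negligible Schwartz function,
\begin{equation}\label{g}
g(v)=MT\sum_\pm e^{\pm2iTv}g_0(\pm Mv),
\end{equation}
where $g_0(v)$ is $e^{-v^2}$ times a polynomial with bounded coefficients. By \eqref{RS}, the diagonal term of \eqref{Kuz} contributes $O(MT^{1+\epsilon})$ for each $\phi$. With $r=cn_2$, the other terms are
\begin{multline*}
\mathcal S^\pm_\phi=N^{-1/2}\sum_{r\ge1}\frac1r\sum_{n_2\mid r}\sum_{n_1}n_2A_\phi(n_1,n_2)S(n_1,\pm1;r/n_2)\\
\times w\Big(\frac{n_1n_2^2}N\Big)H^\pm\Big(\frac{4\pi\sqrt{n_1n_2^2}}r\Big).
\end{multline*}
The terms with $D=\sqrt N/r\le T^{1-\epsilon}$ are negligible (see \cite[\S3.1]{LNQ} and \cite[\S7]{You}). So we keep only $r\le T^{1/2+\epsilon}$ with $D>T^{1-\epsilon}$. In $H^\pm$ we then insert \eqref{g} and restrict smoothly to $T^{-A}\ll|v|\ll(\log T)/M$, with $A$ large.

\subsection{Applying the Voronoi formula}
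By \eqref{rev}, with $y=Nn/r^3$,
\begin{equation}\label{S}
\mathcal S^\pm_\phi=\sum_r\frac{\sqrt N}{r^2}\sum_{n\ne0}A_\phi(1,|n|)\,e\Big(\pm\frac nr\Big)\int w(x)H^\pm(4\pi D\sqrt x)J_\phi(-xy)\,dx .
\end{equation}
Here $|y|=|n|D^3/\sqrt N\ge T^{3/2-\epsilon}$.

\section{Results on the Hankel transform}\label{secHankel}

The following is a version of \cite[Lemma 4.1]{LNQ} and \cite[Lemma 8.2]{You} with a weight that does not depend on $\phi$.

\begin{lem}\label{Hankel}
The sums $\mathcal S^\pm_\phi$ reduce to expressions
\begin{equation}\label{dualint}
M\int\beta(t)L(1/2+it,\phi)\,dt,
\end{equation}
where $\beta$ is independent of $\phi$, is supported on $|t|\le T^{1+\epsilon}/M$, and satisfies $\int_{-U}^U|\beta|^2\ll U$ for $U\ge T^{4/5}$.
\end{lem}

\begin{proof}
Since $\nu_\phi^2|y|^{-1/3}\le T^{-1/5+\epsilon}$, we may insert \eqref{Bessel} in \eqref{S} with negligible error. The form $\phi$ then enters the integral only through the constants $B^\pm_j(\nu_\phi)$, which are compensated by $|y|^{-j/3}$.

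Put $B=D\cosh v$ in the $+$ case and $B=D|\sinh v|$ in the $-$ case. By stationary phase \cite{KPY},
\[
\int w(x)\cos(4\pi B\sqrt x)\,e(-3(xy)^{1/3})\,dx=|y|^{-1/6}e(-y/B^2)\,w^*(y,B)+O(|y|^{-A}),
\]
where the cube root is real, and $w^*$ vanishes unless $|y|\asymp B^3$ and is inert on dyadic ranges. As $y/D^2=n/r$,
\[
e(\pm n/r)\,e(-y/B^2)=e\big(\pm(n/r)\tau(v)\big),\qquad\tau(v)=(\tanh v)^{\pm2}.
\]
Split $r,|n|,|v|$ into dyadic ranges of sizes $R,N_1,v_0$, and separate variables. Then $\mathcal S^\pm_\phi$ reduces to
\begin{gather*}
M\sum_{r,n\ge1}\frac{A_\phi(1,n)}{\sqrt{rn}}\,w_1\Big(\frac rR\Big)w_2\Big(\frac n{N_1}\Big)\Phi\Big(\frac nr\Big),\\
\Phi(x)=T\,w_3\Big(\frac{xR}{N_1}\Big)\int w_4\Big(\frac v{v_0}\Big)e^{\pm2iTv}e(\pm x\tau(v))\,dv,
\end{gather*}
with inert $w_i$ and arbitrary signs.

In $\lambda(t)=\int\Phi(x)x^{-it}dx/x$, take $x\tau(v)$ as a new variable and separate variables again. This reduces $\lambda(t)$ to $Tv_0I_1I_2$ times a factor of modulus one, where
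\[
I_1=\int w_5(z)e(az)z^{-it}dz,\qquad I_2=\int w_6(z)e^{\pm2iTv_0z}\tau(v_0z)^{it}dz
\]
for some real $a$. The first two derivatives of $\log\tau(v_0z)$ have size $\asymp1$. So $I_1,I_2\ll T^\epsilon(1+|t|)^{-1/2}$ by the second derivative test. By partial integration, $I_2$ is negligible and of rapid decay in $t$ unless $|t|\asymp Tv_0$ or $|t|+Tv_0\le T^\epsilon$. Hence $\lambda(t)\ll T^\epsilon$, and we may restrict to $|t|\le T^{1+\epsilon}/M$.

Mellin inversion of $\Phi$ and $w_2$ now gives \eqref{dualint}. Up to a reflection and a shift by $O(T^\epsilon)$, the weight $\beta$ is $T^{-\epsilon}\lambda(t)\sum_rw_1(r/R)r^{-1/2-it}$. Since $R\ll T^{1/2+\epsilon}$, the last assertion follows from \eqref{hybrid}.
\end{proof}

\section{A large sieve for Kloosterman sums}\label{secKl}

\begin{prop}\label{KLS}
Let $C,K,X\ge1/2$, and let $I$ be an interval of length $Y\ge1$. Then
\[
\int_I\sum_{c\sim C}\sum_{\substack{|k|\sim K\\(k,c)=1}}\frac1c\Big|\sum_{n\sim X}a_nS(\bar k,n;c)n^{iy}\Big|^2dy\ll(CKXY)^\epsilon\,\Delta\sum|a_n|^2,
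\]
where $\Delta=\Delta(C,K,X,Y)$ is
\[
\Big(K^{1/2}+\frac KC\Big)X+K^{1/4}CX^{1/2}+Y\Big((CK)^{4/3}+C^{3/2}K^{3/4}+CKX^{1/4}\Big).
\]
\end{prop}

We omit factors $(CKXY)^\epsilon$ in the proof.

\subsection{Poisson summation}
Allowing $n$ to be negative, we may take $k>0$. Fix a Schwartz function $w\ge0$ with $w\ge1$ on $[-4,4]$ and $\widehat w$ supported in $[-1,1]$. Let $P\ge X/Y$ be a parameter. By \eqref{Gal} and duality, the best constant in the proposition is $\ll Y\sup\mathcal B$, where
\[
\mathcal B=\sum_{n\in\Zz}w\Big(\frac{n-n_0}P\Big)\Big|\sum_{c,k}\alpha(c,k)c^{-1/2}S(\bar k,n;c)\Big|^2 .
\]
The supremum is over $|n_0|\asymp X$ and $\|\alpha\|_2=1$, with $\alpha(c,k)=0$ for $(c,k)>1$. Poisson summation gives
\begin{equation}\label{Poisson}
\mathcal B=P\sum_{h\in\Zz}\sum_{c_1,k_1,c_2,k_2}\frac{\alpha(c_1,k_1)\overline{\alpha(c_2,k_2)}}{\sqrt{c_1c_2}}\,\widehat w\Big(\frac{-Ph}{c_1c_2}\Big)e\Big(\frac{n_0h}{c_1c_2}\Big)\mathfrak C_h,
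\end{equation}
where
\[
\mathfrak C_h=\sum_{x_1c_2-x_2c_1=h}e\Big(\frac{\overline{k_1x_1}}{c_1}-\frac{\overline{k_2x_2}}{c_2}\Big).
\]
Here $(x_1,x_2)$ runs over $\Zz^2$ modulo multiples of the vector $(c_1,c_2)$, with $x_i$ coprime to $c_i$.

If $h=0$, then $c_1=c_2$ and $x_1=x_2$. By Parseval these terms give $O(P(1+K/C))$. If $C\le K$, take $P=X/Y+5C^2$. Then no other $h$ occurs, and the proposition follows. From now on assume $K<C$.

\subsection{The character sum}
Let $h\ne0$. If $(a_1,k_1)=(a_2,k_2)=1$, define
\[
\Theta(a_1,a_2)=\sum_{u_1\bmod hk_1}\ \sum_{u_2\bmod hk_2}e\Big(-\frac{u_1}{hk_1}-\frac{u_2}{hk_2}\Big),
\]
where the sum is restricted by
\begin{equation}\label{cong}
u_1a_1\equiv a_2\ (hk_1),\qquad u_2a_2\equiv a_1\ (hk_2),\qquad u_1u_2\equiv1\ (h).
\end{equation}
Otherwise put $\Theta(a_1,a_2)=0$. In each variable $\Theta$ has period $m=|h|[k_1,k_2]$.

\begin{lem}\label{recip}
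We have
\[
\mathfrak C_h=e\Big(\frac{c_2}{hk_1c_1}+\frac{c_1}{hk_2c_2}\Big)\sum_{l\mid(c_1,c_2)}\mu(l)\,\Theta(c_1/l,c_2/l).
\]
\end{lem}

\begin{proof}
Given $(x_1,x_2)$, choose matrices $\gamma_i=\left(\begin{smallmatrix}x_i&*\\c_i&k_id_i\end{smallmatrix}\right)\in\SL(2,\Zz)$, so that $d_i\equiv\overline{k_ix_i}\pmod{c_i}$. Then $\gamma=\gamma_1^{-1}\gamma_2=\left(\begin{smallmatrix}u_1&*\\h&u_2\end{smallmatrix}\right)$, and
\begin{equation}\label{ud}
c_2=u_1c_1+hk_1d_1,\qquad c_1=u_2c_2-hk_2d_2 .
\end{equation}
So $u_i$ is well defined modulo $hk_i$, and \eqref{cong} holds with $a_i=c_i$.

Conversely, a solution of \eqref{cong} determines $\gamma$, and determines $d_1,d_2$ by \eqref{ud}. These satisfy $(c_1,k_1d_1)\gamma=(c_2,k_2d_2)$. If $c_1$ and $d_1$ are coprime, we recover $\gamma_1$ and $\gamma_2=\gamma_1\gamma$ up to a common left factor $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$. Thus the pairs $(x_1,x_2)$ correspond bijectively to the solutions with $c_1,d_1$ coprime.

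By \eqref{ud}, $e(d_1/c_1-d_2/c_2)$ is the stated product of phases. Finally, detect the coprimality by M\"obius inversion. If $l$ divides $c_1$ and $d_1$, it divides $c_2$ and $k_2d_2$, hence $d_2$. This happens exactly when \eqref{cong} holds with $a_i=c_i/l$.
\end{proof}

Write $\rad(n)=\prod_{p\mid n}p$. The squarefull part of $k$ is the product of the prime powers $p^a\|k$ with $a\ge2$. For $q\mid m$ put
\[
\mathcal E(b;m,q)=\sum_{\substack{x\bmod m\\(x,q)=1}}\Big|\sum_ab(a)e(ax/m)\Big|^2 .
\]

\begin{lem}\label{norm}
Suppose $k_1$ and $k_2$ have the same squarefull part. Let $q_1$ be the product of the primes dividing $k_1$ but not $hk_2$, and define $q_2$ symmetrically. For finitely supported $b_1,b_2$,
\[
\sum_{a_1,a_2}b_1(a_1)b_2(a_2)\Theta(a_1,a_2)\ll\frac{m^\epsilon}{\rad(m)^{1/2}}\big(\mathcal E(b_1;m,q_2)+\mathcal E(b_2;m,q_1)\big).
\]
\end{lem}

\begin{proof}
The $m\times m$ matrix $\Theta$ is a tensor product of matrices $\Theta_p$ for $p\mid m$. Let $p^{e_i}\|hk_i$, with $e_1\ge e_2$ by symmetry. We claim that $\Theta_p$ has operator norm at most $2p^{e_1-1/2}$. Below, $z_1,z_2$ are integers coprime to $p$.

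If $e_2=0$, then $p\mid q_1$ and $e_1=1$, and $\Theta_p=1_{p\nmid a_1}e(z_1a_2\bar a_1/p)$. This has norm $\sqrt p$ and mean zero in $a_2$.

If $e_2\ge1$, then $u_1$ is a unit and $u_2\equiv\bar u_1\pmod{p^{e_2}}$. For $p\nmid k_2$ this is the last condition in \eqref{cong}. For $p\mid k_2$ it holds because $a_1$ and $a_2$ are units. So, apart from some rows and columns that are set to zero, $\Theta_p$ equals
\[
\sideset{}{^*}\sum_{u\bmod p^{e_1}}e\Big(\frac{z_1u}{p^{e_1}}+\frac{z_2\bar u}{p^{e_2}}\Big)1_{ua_1\equiv a_2\,(p^{e_1})} .
\]
This is a combination of commuting permutation matrices. Its norm is therefore at most the maximum, over characters $\chi$ modulo $p^{e_1}$, of
\[
\Big|\sideset{}{^*}\sum_{u\bmod p^{e_1}}\chi(u)\,e\Big(\frac{z_1u}{p^{e_1}}+\frac{z_2\bar u}{p^{e_2}}\Big)\Big| .
\]
For $e_1=1$ this is at most $2\sqrt p$ by Weil's bound. For $e_1\ge2$, averaging over $u\mapsto u(1+jp^{e_1-1})$ confines $u$ to at most two classes modulo $p$. The claim follows.

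Hence $\Theta$ has norm $O(m^{1+\epsilon}\rad(m)^{-1/2})$. In $a_1$ it involves only frequencies $x/m$ with $(x,q_2)=1$, and similarly in $a_2$. Parseval's identity completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{KLS}}
We split the left side of the proposition according to the squarefull part $\fr$ of $k$, and choose $P$ separately for each $\fr$. So let $\alpha$ be supported on one such class.

Insert Lemma \ref{recip} into the terms of \eqref{Poisson} with $|h|\sim H\ll C^2/P$. The exponential in that lemma has bounded argument, so its Taylor series separates the variables at bounded cost. The remaining weight depends on $c_1,c_2$ only through $c_1c_2$. By Mellin inversion and the second derivative test, it equals $C^{-1}\int\Psi_h(\tau)(c_1c_2)^{i\tau}d\tau$, where
\[
\Psi_h(\tau)\ll W^{-1/2}(1+|\tau|/W)^{-2},\qquad W=1+XH/C^2 .
\]
By Lemma \ref{norm} and symmetry, we are left with
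\begin{equation}\label{left}
\frac PC\sum_{l,k_1}\sum_{|h|\sim H}\int|\Psi_h(\tau)|\sum_{k_2}\frac{\mathcal E(b_\tau;m,q_2)}{\rad(m)^{1/2}}\,d\tau .
\end{equation}
Here $b_\tau(a)=b(a)a^{i\tau}$, where $b$ is independent of $k_2$ and $|b(a)|\le|\alpha(la,k_1)|$.

Fix $h$ and $k_1$, and write $k_2=\fr dq_2$ with $d\mid hk_1$. For fixed $d$ we have $q_2\sim E=K/(\fr d)$ and $m=m_0q_2$. The factor $m_0\ll HKd$ is independent of $q_2$ and coprime to it, and $\rad(m)=\rad(hk_1)q_2$. As $q_2$ varies, the fractions $x/m$ with $(x,q_2)=1$ are distinct and $(4m_0E^2)^{-1}$-spaced. By \eqref{hybrid}, the integral in \eqref{left} is
\[
\ll\rad(hk_1)^{-1/2}\big(HK^{5/2}\fr^{-3/2}W^{1/2}+CW^{-1/2}\big)\sum_a|\alpha(la,k_1)|^2 .
\]
As in \cite{DLY}, Rankin's trick gives $\sum_{|h|\sim H}\rad(hk_1)^{-1/2}\ll(H/\rad(k_1))^{1/2}$. Moreover $\rad(k_1)\asymp K\rad(\fr)/\fr$, and the sum over $l$ costs only a divisor function. The resulting bound increases with $H$, so we put $H=C^2/P$. With $\Lambda=P^2/(P+X)$ we obtain
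\[
\mathcal B\ll P+\rad(\fr)^{-1/2}\Big(\frac{C^2K^2}{\fr\Lambda^{1/2}}+\frac{C(\fr\Lambda)^{1/2}}{K^{1/2}}\Big).
\]

Now take $P=X/Y+\Lambda_1+(\Lambda_1X)^{1/2}$, where
\[
\Lambda_1=\fr^{-3/2}\min\big\{(CK)^{4/3},\ CK^{5/2},\ (CK)^2X^{-1/2}\big\}.
\]
Then $\Lambda\asymp X/Y^2+\Lambda_1$. Writing $\varrho=\fr^{-1/4}\rad(\fr)^{-1/2}$, and using $\fr^{-3/4}\le\varrho$ and $\fr\le 2K$, we find
\[
Y\mathcal B\ll X+\varrho K^{1/4}CX^{1/2}+\varrho Y\big((CK)^{4/3}+C^{3/2}K^{3/4}+CKX^{1/4}\big).
\]
There are $O(K^{1/2})$ squarefull $\fr\le2K$, and the sum of $\varrho$ over them is $O(K^\epsilon)$. This proves the proposition. \qed

\section{End game: the large sieves}

\subsection{Reduction to Dirichlet polynomials}
We return to \eqref{dualint}. The approximate functional equation, \eqref{hybrid} and \eqref{RS} give $\int_{|t|\le T^{4/5}}|L(1/2+it,\phi)|^2dt\ll T^{6/5+\epsilon}$. So the range $|t|\le T^{4/5}$ contributes $O(MT^{1+\epsilon})$ for each $\phi$.

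Now let $|t|\sim U$ with $T^{4/5}\le U\le T^{1+\epsilon}/M$. For $s=1/2+it$, the functional equation gives
\[
L(s,\phi)=\frac1{2\pi i}\int_{(2)}\sum_nA_\phi(1,n)\Big(\frac{U^{3u/2}}{n^{s+u}}+\frac{U^{-3u/2}G^0_{\nu_\phi}(s-u)}{n^{1-s+u}}\Big)e^{u^2}\frac{du}u .
\]
Split $n$ smoothly into dyadic ranges, whose size we now denote by $N$. Only $N\le U^{3/2}T^\epsilon$ matters. Move to $\operatorname{Re}u=\epsilon$ and truncate at $|\operatorname{Im}u|\le\log T$. Since $\nu_\phi^2\le U$, partial integration in $t$ and \eqref{St2} allow us to replace $G^0_{\nu_\phi}$ by $G^0_0$, which we absorb into the weight. So this part of \eqref{dualint} reduces to $MU^{1/2}\ell_\phi$, where
\[
\ell_\phi=N^{-1/2}\sum_nA_\phi(1,n)F(n/N),\qquad F(x)=w(x)\int_{|t|\sim U}\beta_1(t)x^{it}dt .
\]
Here $w$ is inert, $\|\beta_1\|_2\le1$, and neither depends on $\phi$. We have $\|F\|_2\ll1$, and $\sum_n|F(n/N)|^2\ll U+N$ by the dual of \eqref{hybrid}.

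If $N\le U$, then $\ell_\phi\ll U^{1/2}T^\epsilon$ by \eqref{RS}, which is acceptable. Since $MU^{1/2}\le(MT)^{1/2}T^\epsilon$, Theorem \ref{main} follows by Cauchy--Schwarz from the next result.

\begin{prop}\label{dual}
Let $T^{4/5}\le U\le VT^\epsilon$, $U\le N\le U^{3/2}T^\epsilon$ and $1\le Z\le V^{3/20}$. Then
\[
\sum_{\nu_\phi\sim Z}|\ell_\phi|^2\ll T^\epsilon V^{41/32}.
\]
\end{prop}

Lemma \ref{family} gives the bound $T^\epsilon(N+Z^4N^{1/3})$, which suffices for $N\le U^{41/32}$. So assume $N>U^{41/32}$.

\subsection{The Farey dissection}
Write $F(x)=w_0(x)\int\widehat F(\eta)e(\eta x)\,d\eta$, where the fixed function $w_0\in C_c^\infty(0,\infty)$ equals $1$ on the support of $w$. By partial integration we may restrict to $|\eta|\asymp U$. Put $Q=N^{1/2}U^{-1/8}$. By Dirichlet's theorem we may assign to each $\eta$ one representation
\[
\eta=Nk/c+\xi,\qquad(k,c)=1,\quad c\le Q,\quad|\xi|\le N/(cQ).
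\]
As $N/Q=o(U)$, we have $|k|\asymp cU/N$.

Let $Y_0=ZT^\epsilon$. We split into $O(\log^2T)$ pieces, on which $c\sim C$, $|k|\sim K\asymp CU/N$, and either $|\xi|\sim Y\ge Y_0$ or $|\xi|\le Y=Y_0$. Since $Z\le U^{1/4}$, in both cases $CY\ll QU^{1/4}T^\epsilon$. One piece contributes
\[
N^{-1/2}\sum_{c,k}\sum_nA_\phi(1,n)\,e(nk/c)\,F_{c,k}(n/N),
\]
where $F_{c,k}(x)=w_0(x)\int\widehat F(Nk/c+\xi)e(\xi x)\,d\xi$, integrated over the $\xi$ assigned to $k/c$ in this piece. For bounded $\sigma$, Plancherel's theorem gives
\begin{equation}\label{Planch}
\sum_{c,k}\int|\widetilde F_{c,k}(\sigma+iy)|^2dy\ll\sum_{c,k}\|F_{c,k}\|_2^2\ll1 .
\end{equation}
Moreover $\widetilde F_{c,k}(\sigma+iy)$ is negligible and of rapid decay outside $|y|\asymp Y$ in the first case, and outside $|y|\ll Y$ in the second.

Apply \eqref{Vor}. By \eqref{St1} with $\sigma$ large and negative, we may restrict to
\[
m^2n\sim X\le X_*T^\epsilon,\qquad X_*=(CY)^3/N .
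\]
We must then bound the sum over $\phi$ of $|\ell'_\phi|^2$, where
\[
\ell'_\phi=\int_{(\sigma)}G^\delta_{\nu_\phi}(s)\sum_{m^2n\sim X}\frac{A_\phi(m,n)}{\sqrt n}\sum_{\substack{c,k\\m\mid c}}\widetilde F_{c,k}(s)\frac{S(\pm\bar k,n;c/m)}{\sqrt c}\Big(\frac{m^2nN}{c^3}\Big)^{s-1/2}ds .
\]
Take $\sigma=1/2$ if $X\ge Z^6$ and $\sigma=5/6$ otherwise. The second choice compensates for the loss in Lemma \ref{family} when $X$ is small.

\subsection{Removing the dependence on $\phi$}
We claim that the range of $y=\operatorname{Im}s$ splits into $O(J)$ intervals $I$ of length $Y/J\ge1$, with $J\ll T^\epsilon(1+Z^2/Y)$, on which
\begin{gather*}
G^\delta_{\nu_\phi}(\sigma+iy)=B_{\phi,I}\,\rho_{\phi,I}(y)\,e^{i\vartheta(y)},\\
|\rho_{\phi,I}|+|I||\rho'_{\phi,I}|\ll1,\qquad\sum_IB_{\phi,I}^2\ll T^\epsilon JY^{3-6\sigma},
\end{gather*}
where $B_{\phi,I}>0$, and $\vartheta$ is real and independent of $\phi$.

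In the first case, take $J=\lceil Z^2/Y\rceil$, $\vartheta=\arg G_0^\delta$ and $B_{\phi,I}=Y^{3/2-3\sigma}$, and use \eqref{St2}. In the second case, take unit intervals, $\vartheta=0$ and $B_{\phi,I}=\max_I\mathfrak q_{\nu_\phi}^{1/2-\sigma}\log T$. The claim then follows from \eqref{St1}, Cauchy's estimate for the derivative, and $\int\mathfrak q_\nu(y)^{-2/3}dy\ll1/\nu$.

Now apply, in this order, Cauchy--Schwarz over $I$, the inequality \eqref{sep}, and Lemma \ref{family}. Since $1/n\asymp m^2/X$, we find that $\sum_\phi|\ell'_\phi|^2$ is at most $T^\epsilon J(X/X_*)^{2\sigma-1}(1+Z^4X^{-2/3})$ times
\[
\sum_I\sum_mm\sum_{n\sim X/m^2}\Big|\int_I\sum_{\substack{c,k\\m\mid c}}\alpha_m(c,k,y)\frac{S(\pm\bar k,n;c/m)}{\sqrt{c/m}}\,n^{iy}dy\Big|^2,
\]
for some coefficients with $|\alpha_m(c,k,y)|\ll|\widetilde F_{c,k}(\sigma+iy)|$. To the $n$-sum we apply the dual form of Proposition \ref{KLS}. Term by term,
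\[
m\,\Delta(C/m,K,X/m^2,Y/J)\le\Delta(C,K,X,Y/J).
\]
By \eqref{Planch}, the divisor bound and our choice of $\sigma$,
\begin{equation}\label{final}
\sum_{\nu_\phi\sim Z}|\ell'_\phi|^2\ll T^\epsilon\big(1+Z^4X_*^{-2/3}\big)\,J\,\Delta(C,K,X_*,Y/J).
\end{equation}

\subsection{Conclusion}
We omit factors $T^\epsilon$. Put $\kappa=C/Q$ and $\upsilon=YU^{-1/4}$. Then
\begin{gather*}
\kappa\ll1,\qquad\kappa\upsilon\ll1,\qquad\upsilon\ge ZU^{-1/4},\qquad U^{33/64}\le Q\ll U^{5/8},\\
K\asymp\kappa U^{3/4}/Q\ll C,\qquad X_*=(\kappa\upsilon)^3QU^{1/2},\qquad J\ll1+Z^2U^{-1/4}/\upsilon\ll Z .
\end{gather*}
The table lists the five terms $E$ of $J\Delta(C,K,X_*,Y/J)$ and the bounds that these relations imply.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
E&\text{bound for }E&\text{bound for }Z^4X_*^{-2/3}E\\\hline
J\kappa^{7/2}\upsilon^3Q^{1/2}U^{7/8}&U^{19/16}+Z^2U^{15/16}&Z^5U^{11/24}\\
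J\kappa^{11/4}\upsilon^{3/2}Q^{5/4}U^{7/16}&U^{39/32}+Z^2U^{31/32}&Z^{9/2}U^{19/32}\\
\kappa^{8/3}\upsilon U^{5/4}&U^{5/4}&Z^3U^{79/96}\\
\kappa^{9/4}\upsilon Q^{3/4}U^{13/16}&U^{41/32}&Z^3U^{25/32}\\
\kappa^{11/4}\upsilon^{7/4}Q^{1/4}U^{9/8}&U^{41/32}&Z^{15/4}U^{31/48}
\end{array}
\]
Every monomial $Z^aU^b$ in the last two columns has $3a/20+b\le41/32$. Since $Z\le V^{3/20}$ and $U\le VT^\epsilon$, the right side of \eqref{final} is $O(T^\epsilon V^{41/32})$. This proves Proposition \ref{dual}, and with it Theorem \ref{main}. \qed

\end{document}
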